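\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\C}{{\mathbb C}}
\nc{\R}{{\mathbb R}}
\nc{\g}{{\mathfrak g}}
\nc{\h}{{\mathfrak h}}
\nc{\n}{{\mathfrak n}}
\nc{\sw}{{\mathfrak{sl}}}
\nc{\al}{\alpha}
\nc{\chal}{\check{\alpha}}
\nc{\la}{\lambda}
\nc{\La}{\Lambda}
\nc{\ga}{\gamma}
\nc{\ep}{\epsilon}
\nc{\si}{\sigma}
\nc{\pa}{\partial}
\nc{\wt}{\widetilde}
\nc{\wh}{\widehat}
\nc{\mc}{\mathcal}
\nc{\lan}{\langle}
\nc{\ran}{\rangle}
\nc{\ad}{\on{ad}}
\nc{\Op}{\on{Op}}
\nc{\Sing}{\on{Sing}}

\begin{document}

\title[Opers and Bethe Ansatz for arbitrary Kac-Moody algebras]{Opers,
Gaudin hamiltonians and Bethe Ansatz for arbitrary Kac-Moody algebras}
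\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

\subsection{}

Let $\g$ be the Kac-Moody algebra of a generalized Cartan matrix
$(a_{ij})_{i,j \in I}$, where $a_{ij} = \lan \al_j,\chal_i \ran$. We do
{\em not} assume that the matrix is symmetrizable. Write $V_\la$ for the
irreducible module of highest weight $\la$. Fix dominant integral weights
$\la_1,\ldots,\la_N$ and distinct complex numbers $z=(z_1,\ldots,z_N)$,
and put
$$
V = V_{\la_1} \otimes \ldots \otimes V_{\la_N}.
$$
The {\em Bethe Ansatz equations} for distinct points $w_1,\ldots,w_m$ of
colors $i_1,\ldots,i_m \in I$ are
\begin{equation} \label{BAE}
B_a(w) := \sum_{s=1}^N \frac{\lan \la_s,\chal_{i_a} \ran}{w_a-z_s} -
\sum_{b \neq a} \frac{a_{i_a i_b}}{w_a-w_b} = 0, \qquad a=1,\ldots,m.
\end{equation}
The {\em weight} of a solution is $\nu = \sum_s \la_s - \beta$, where
$\beta = \sum_a \al_{i_a} = \sum_i \beta_i \al_i$. Let $\Sing_\nu V$ be the
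space of vectors of weight $\nu$ in $V$ that are singular, i.e., killed by
all $e_i$. For dominant $\nu$ its dimension is the multiplicity of $V_\nu$
in $V$.

When $\g$ is finite-dimensional, the meaning of \eqref{BAE} is well
understood. The generalized Gaudin hamiltonians of Feigin, Frenkel and
Reshetikhin \cite{FFR} act on $\Sing_\nu V$. Frenkel \cite{F} embedded
their spectrum into the set of opers with trivial monodromy on the
projective line, for the Langlands dual group. He also showed that the
solutions of \eqref{BAE} belonging to one oper fill an open subset of a
flag manifold. The embedding was shown to be a bijection by Mukhin, Tarasov
and Varchenko \cite{MTV2} in type $A$ and by Rybnikov \cite{Ry} in general.

\subsection{}

Frenkel extended his description of the solutions to all Kac-Moody
algebras, symmetrizable or not \cite[Sect.~5]{F}. The relation between
opers and hamiltonians was left open there, since it rests on the center
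of the affinization of $\g$ at the critical level. For symmetrizable $\g$,
Mukhin and Varchenko \cite{MV1} conjectured its numerical form: for generic
$z$, the number of ``populations'' of solutions is the multiplicity of
$V_\nu$ in $V$. In the non-symmetrizable case there is no invariant form,
no Casimir operator and no master function, and even the quadratic Gaudin
hamiltonians are not defined.

In this paper we construct commuting hamiltonians for every $\g$, and we
prove that their spectrum is exactly the set of opers.

Encode the points $w_a$ by the monic polynomials $y_i(t) = \prod_{i_a=i}
(t-w_a)$. The corresponding Miura oper is
\begin{equation} \label{miura}
\pa_t + p_{-1} - \sum_s \frac{\la_s}{t-z_s} + \sum_i
\frac{y_i'(t)}{y_i(t)}\, \al_i,
\end{equation}
where $p_{-1}$ is the sum of the negative Chevalley generators of $^L\g$.
We now allow roots to collide with each other and with the $z_s$. We call
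$y=(y_i)$ {\em regular} if the singularities that it contributes to
\eqref{miura} can be removed locally by gauge transformations along simple
roots (see Section \ref{reproduction}). Each population, i.e., each class
of regular tuples under such transformations, contains solutions of
\eqref{BAE} and exactly one tuple of dominant weight. We therefore denote
by $\Op_\nu(z)$ the set of regular tuples of a given dominant weight $\nu$.

\bigskip

\noindent{\bf Theorem 1.} {\em Let $\g$ be an arbitrary Kac-Moody algebra
and $\nu = \sum_s \la_s - \beta$ a dominant weight. There are commuting
operators $Q_i(t)$, $i \in I$, on $\Sing_\nu V$, polynomial in $z$ and
monic polynomial of degree $\beta_i$ in $t$, with the following property.

For any distinct $z_1,\ldots,z_N \in \C$, the joint eigenvalues of
$(Q_i(t))$ are precisely the tuples $y \in \Op_\nu(z)$. The eigenspace of
$y$ is the line spanned by the Bethe vector $\psi(y)$, which is non-zero.
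The space $\Sing_\nu V$ is the regular representation of the algebra
generated by the coefficients of the $Q_i(t)$.}

\bigskip

The first coefficients are explicit. Let $N_{s,i}$ act on a tensor product
of weight vectors by the number of generators $f_i$ that occur in the $s$th
factor. Let $\on{pr}$ be the orthogonal projection onto $\Sing_\nu V$. Then
\begin{equation} \label{first}
Q_i(t) = t^{\beta_i} - H_i \, t^{\beta_i-1} + \ldots, \qquad H_i =
\sum_{s=1}^N z_s \, \on{pr} \circ N_{s,i}.
\end{equation}
For symmetrizable $\g$, the algebra of Theorem 1 contains the usual Gaudin
hamiltonians (Remark \ref{gaudin}).

\bigskip

\noindent{\bf Theorem 2.} {\em If $z_1,\ldots,z_N$ are real and distinct,
then all tuples in $\Op_\nu(z)$ have real coefficients, and their Bethe
vectors form an orthogonal basis of $\Sing_\nu V$.

For such $z$, and for all $z$ in a non-empty Zariski open subset of $\C^N$,
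the number of populations containing a tuple of weight $\nu$ equals the
multiplicity of $V_\nu$ in $V$.}

\bigskip

This proves the conjecture of \cite{MV1}, and the Kac-Moody analogue of
\cite[Conjecture 1]{F}, with no condition on the Cartan matrix. Tuples with
colliding roots cannot be left out, even for $\sw_3$ \cite{MV3}.

\subsection{}

The main difficulty is compactness. In a family of solutions, a group of
roots might shrink to a point or escape to infinity, and leave behind a
solution of dominant weight with at most one marked point. For
symmetrizable $\g$ one excludes this by adding up the equations $w_a B_a=0$
with suitable coefficients, which computes the eigenvalue of the Casimir
operator. In general no such coefficients exist. We use instead the
following statement about Verma modules.

\bigskip

\noindent{\bf Theorem 3.} {\em For every Kac-Moody algebra and all dominant
integral weights $\nu \neq \la$ we have $\on{Hom}_\g(M_\nu,M_\la) = 0$.}

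\bigskip

To prove it we add a vertex to the Dynkin diagram. A trace identity in the
larger algebra, together with positivity of the contravariant form, then
takes the place of the Casimir operator.

Once compactness is known, the projector onto the span of the Bethe vectors
extends to a regular function of $z$. It is bounded for real $z$, hence
constant. Finally we add marked points near infinity to show that it is the
identity.

\subsection{}

Several ingredients come from earlier work. Reproduction and populations
were introduced in \cite{MV1}, and they were interpreted by gauge
transformations in \cite{F}. The weight function is that of Schechtman and
Varchenko \cite{SchV}. In the symmetrizable case its properties, including
orthogonality and the norm formula, are developed in \cite{RV,MV2,V}. Our
formula \eqref{scalar} extends Richardson's formula \cite{Ri} for $\sw_2$.
Deducing reality from self-adjointness is the idea of \cite{MTV1}.
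Identifications of algebras of hamiltonians with local algebras of
solutions appear in \cite{MTV2,V}. For symmetrizable $\g$, Theorem 3 is
classical (see \cite{Kac}).

To our knowledge, the published literature does not contain Theorems 1 and
2 even for affine $\g$; see \cite{GM} for recent work on populations for
$\wh{\sw}_2$. We do not construct an analogue of the center at the critical
level, and we make no claim about the local hamiltonians of the affine
Gaudin model conjectured in \cite{FF,LVY}.

\subsection{Plan of the paper.}

Section \ref{modules} treats positivity and Theorem 3. In Section
\ref{opers} we study regular tuples and show that their local deformations
are unobstructed. In Section \ref{vectors} we attach a Bethe vector to
every regular tuple. Section \ref{limits} establishes compactness. In
Section \ref{model} we construct the hamiltonians and prove Theorems 1
and 2.

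\section{Highest weight modules} \label{modules}

We follow \cite{Kac}. Thus $\g = \n_- \oplus \h \oplus \n_+$ has no
non-zero ideal meeting $\h$ trivially, and the simple roots are linearly
independent. The Serre relations hold in $\g$, and $V_\la$ is integrable
for dominant integral $\la$. We write $Q_+$ for the positive cone of the
root lattice, $|\ga|$ for the height, $W$ for the Weyl group, and $\si
\cdot \la = \si(\la+\rho)-\rho$. Let $X \mapsto X^*$ be the linear
anti-involution that exchanges $e_i$ and $f_i$ and fixes $\h$. Let $S$ be
the corresponding contravariant bilinear form on a highest weight module,
or on a tensor product of such modules. In this section we work over $\R$.

\subsection{Positivity}

\begin{prop} \label{positive}
For dominant integral $\la$ the form $S$ on $V_\la$ is positive definite.
\end{prop}

\begin{proof}
We use a folding argument with infinite orbits. There is a forest $\Gamma$,
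with vertices colored by $I$ and with all colors present, such that each
vertex of color $j$ has exactly $-a_{ij}$ neighbors of color $i \neq j$ and
none of color $j$. It can be grown one vertex at a time, because $a_{ij}
\neq 0$ implies $a_{ji} \neq 0$.

Choose integers $\la_x \geq 0$ for $x \in \Gamma$, almost all zero, whose
sum over the vertices of color $i$ is $\lan \la,\chal_i \ran$. Let $\wt V$
be the union of the irreducible modules of highest weight $(\la_x)$ over
the simply-laced Kac-Moody algebras of the large finite subgraphs of
$\Gamma$. Its contravariant form is positive definite \cite[Theorem
11.7]{Kac}.

Every vector of $\wt V$ is killed by almost all $e_x$ and $f_x$. Hence the
sums $E_i = \sum e_x$ and $F_i = \sum f_x$ over the vertices of color $i$
are well-defined, and they are adjoint to each other. Let $\h$ act by $\la$
on the highest weight vector, and let $f_x$ have weight $-\al_i$ if $x$ has
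color $i$. The defining property of $\Gamma$ gives $[E_i,F_j] = \delta_{ij}
\chal_i$. The $F_i$ therefore generate a module of highest weight $\la$
over the Lie algebra defined by the Chevalley relations. Its contravariant
form is definite, so it is irreducible, and hence it is $V_\la$.
\end{proof}

In particular, $V$ is a direct sum of irreducible modules.

\begin{cor} \label{coroot}
Let $X \neq 0$ be a root vector in $\n_-$. Then $[X^*,X]$ is a non-zero
linear combination of the $\chal_i$ with non-negative coefficients.
\end{cor}

\begin{proof}
For dominant integral $\la$ we have $\lan \la,[X^*,X] \ran =
S(Xv_\la,Xv_\la) \geq 0$. If $[X^*,X]=0$, then $X$ kills the highest weight
vectors of all these $V_\la$. Take a non-zero root vector of minimal height
with this property. Its root is not simple, and by minimality it commutes
with all $e_i$. This contradicts \cite[Lemma 1.5]{Kac}.
\end{proof}

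\subsection{Two lemmas}

\begin{lem} \label{trace}
Let $X \in \g_{-\eta}$ with $\eta>0$. Put $h=[X^*,X]$, and let $\tau_\al$
be the trace of $\ad X^* \ad X$ on $\g_\al$. Then
$$
\tau_\al = \tau_{\eta-\al}, \qquad \sum_{0<\al<\eta} \tau_\al = \lan
2\rho-\eta,h \ran.
$$
\end{lem}

\begin{proof}
The number $\tau_\al$ is also the trace of $\ad X \ad X^*$ on
$\g_{\al-\eta}$. Applying the automorphism $Y \mapsto -Y^*$ gives the first
formula. In particular $\tau_\eta = \tau_0 = \lan \eta,h \ran$.

Let $\pi$ be the projection of $\g$ onto $\n_+$. The operators $\pi \ad a
\, (1-\pi)$ and $(1-\pi) \ad a \, \pi$ have finite rank. So we have the
standard two-cocycle of Tate,
$$
c(a,b) = \on{tr}\bigl(\pi \ad a \, (1-\pi) \ad b \, \pi\bigr) -
\on{tr}\bigl(\pi \ad b \, (1-\pi) \ad a \, \pi\bigr).
$$
It has weight zero, and $c(X^*,X) = \sum_{0<\al\leq\eta} \tau_\al$. Extend
$\rho$ by zero on $\n_\pm$ and put $c'(a,b) = c(a,b) - 2\rho([a,b])$. This
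cocycle vanishes on the pairs $(e_i,f_j)$. From the identity
$$
c'([e_i,a],b) = c'(e_i,[a,b]) - c'(a,[e_i,b])
$$
it follows by induction on the height that $c'$ vanishes on $\n_+ \times
\n_-$. This gives the second formula.
\end{proof}

\begin{lem} \label{minus rho}
If $M_{-\rho}$ contains a singular vector of weight $-\rho-\delta$, then $W
\delta \subset Q_+$.
\end{lem}

\begin{proof}
It suffices to show that the set of such $\delta$ is stable under each
$s_i$. Let $v$ be the singular vector and $r = \lan \delta,\chal_i \ran$.
If $r \leq 0$, then $f_i^{-r} v$ is singular of weight $-\rho-s_i\delta$.

Let $r>0$. Over the $i$th subalgebra $\sw_2$, the module $M_{-\rho}$ is a
direct sum of tensor products of finite-dimensional modules with the Verma
module of highest weight $-1$. These are projective objects of the category
$\mc O$ of $\sw_2$. In a projective object every singular vector of weight
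$-r-1$ has the form $f_i^r v'$ with $e_i v'=0$, as one sees from the list
of indecomposable projectives. So $v = f_i^r v'$, with $v'$ of weight
$-\rho-s_i\delta$. For $j \neq i$ we have $f_i^r e_j v' = 0$, and hence
$e_j v'=0$.
\end{proof}

\subsection{Proof of Theorem 3}

Suppose that $x v_\la \in M_\la$, with $x \in U(\n_-)$, is a singular
vector of dominant weight $\nu = \la-\ga$, where $\ga \neq 0$. Add an index
$0$ to $I$, with
$$
a_{i0} = -\lan \la+\rho,\chal_i \ran, \qquad a_{0i} = -1 \qquad (i \in I).
$$
Let $\g'$ be the resulting Kac-Moody algebra. Its generators $f_i$, $i \in
I$, generate a copy of $\n_-$. From now on $\rho$ refers to $\g'$.

Let $M'$ be a Verma module over $\g'$, with generator $v$, whose highest
weight $\La$ satisfies
$$
\lan \La,\chal_0 \ran = 0, \qquad \lan \La,\chal_i \ran = -1 \quad (i \in
I).
$$
The vector $f_0 v$ is singular, and its weight agrees with $\la$ on the
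$\chal_i$, $i \in I$. Hence $\zeta = x f_0 v$ is a non-zero singular vector
of $M'$.

Put $M = U(\n_-) v$, a copy of $M_{-\rho}$. Let $L$ be the sum of the root
spaces of $\g'$ in which $\al_0$ has coefficient $-1$. Then $\zeta$ lies in
$L \cdot M \simeq L \otimes M$. Write $\zeta = \sum_k X_k \otimes m_k$ with
weight vectors $X_k$ and $m_k$, the $X_k$ being linearly independent and
the $m_k$ non-zero. Let $\La-\delta$ be the weight of one of the $m_k$,
with $|\delta|$ minimal. The equations $e_i \zeta = 0$, $i \in I$, show
that the $m_k$ of this weight are singular in $M$. So $W\delta \subset Q_+$
by Lemma \ref{minus rho}.

Choose a functional $\phi$ on $M$, supported in weight $\La-\delta$, such
that $X = \sum_k \phi(m_k) X_k \neq 0$. Then $X \in \g'_{-\eta}$, where
$\eta = \al_0+\ga-\delta$. Put $h = [X^*,X]$. For $e \in \n_+ \subset \g$,
the equation $e\zeta=0$ gives
\begin{equation} \label{move}
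\sum_k \phi(e m_k) X_k = [X,e].
\end{equation}
Since $X^*$ kills both $\zeta$ and $M$, we also have
$$
\sum_k \phi\bigl([X^*,X_k] m_k\bigr) = 0.
$$
If $m_k$ has weight $\La-\delta-\al$, then $[X^*,X_k] \in \g'_\al$, and
$\al$ does not involve $\al_0$. Negative $\al$ do not occur, by the choice
of $\delta$. The terms with $\al=0$ add up to $\lan \La-\delta,h \ran$. For
$\al>0$, expand $[X^*,X_k]$ in a basis of $\g'_\al$ and apply \eqref{move}
to the basis vectors. We find that these terms add up to the trace
$\tau_\al$ of Lemma \ref{trace}, which vanishes unless $\al<\eta$.

For $0<\al<\eta$, exactly one of $\al$ and $\eta-\al$ involves $\al_0$.
Lemma \ref{trace}, applied to $\g'$, therefore gives $2\lan \La-\delta,h
\ran + \lan 2\rho-\eta,h \ran = 0$. We rewrite this as
\begin{equation} \label{casimir}
\lan \kappa,h \ran = \lan \delta,h \ran, \qquad \kappa =
2\La+2\rho-\al_0-\ga.
\end{equation}

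Now $\lan \kappa,\chal_i \ran = \lan \nu,\chal_i \ran + 1 > 0$ for $i \in
I$, and $\lan \kappa,\chal_0 \ran = |\ga| > 0$. By Corollary \ref{coroot},
the left hand side of \eqref{casimir} is positive.

For the right hand side, choose $\si$ in the Weyl group $W$ of $\g$ so that
$\si\delta \in Q_+$ has minimal height. Then $\lan \si\delta,\chal_i \ran
\leq 0$ for $i \in I$, and also for $i=0$. The standard lift of $\si$ to an
automorphism of $\g'$ preserves $L$ and commutes with $*$. So $\si h =
[Y^*,Y]$ for a root vector $Y \in L$. By Corollary \ref{coroot}, $\lan
\delta,h \ran = \lan \si\delta,\si h \ran \leq 0$. This contradicts
\eqref{casimir}. \qed

\section{Miura opers and populations} \label{opers}

\subsection{Reproduction} \label{reproduction}

A {\em pair} $(T,y)$ on a disc, or on $\C$, consists of holomorphic
functions $T_i, y_i$, $i \in I$, none identically zero. Constant factors in
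them are immaterial. Put
$$
R_i = T_i \prod_{j \neq i} y_j^{-a_{ij}}.
$$
The pair is {\em fertile in direction $i$} if
\begin{equation} \label{wronskian}
y_i \wt y_i' - y_i' \wt y_i = R_i
\end{equation}
has a holomorphic solution $\wt y_i$. A {\em reproduction} then replaces
$y_i$ by a non-zero element of the pencil spanned by $y_i$ and $\wt y_i$.
Reproductions are reversible. By \cite[Sect.~3.3--3.4]{F}, they are the
gauge transformations of \eqref{miura} by elements $\exp(f(t)e_i)$.

The pair is {\em regular at $x$} if successive reproductions turn its germ
at $x$ into one with all $y_i(x) \neq 0$. It is {\em regular} if it is
regular at every point.

At a simple zero of $y_i$ where $R_i \neq 0$, equation \eqref{wronskian} is
locally solvable if and only if $R_i'/R_i = y_i''/y_i'$ at that point. For
\begin{equation} \label{T}
T_i(t) = \prod_s (t-z_s)^{\lan \la_s,\chal_i \ran}
\end{equation}
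this is equation \eqref{BAE}. So solutions of \eqref{BAE} give regular
pairs.

By a {\em limit pair} we mean a pair that is a locally uniform limit of
regular pairs.

\begin{lem} \label{fertile}
Regular pairs and limit pairs are fertile in all directions. Their
reproductions are again regular pairs and limit pairs, respectively.
\end{lem}

\begin{proof}
First we note that fertility and reproduction pass to limits. Indeed, if a
sequence of fertile pairs converges, then the functions
\begin{equation} \label{integral}
\wt y_i = y_i \left( c + \int_{t_0}^t \frac{R_i}{y_i^2}\, dt \right)
\end{equation}
converge on circles that avoid the zeros of the limit of $y_i$, and hence
also inside them.

Next consider, on a disc, the pairs that are fertile in all directions and
in which no $y_i$ has a common zero with $R_i$. Following \cite{MV1},
replace $y_i$ by a member of its pencil that does not vanish at the zeros
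of $R_i$. This excludes only countably many members. By \eqref{wronskian},
the value of $y_i'/y_i$ at the zeros of $R_i$ does not change. These zeros
include those of every $y_j$, $j \neq i$, with $a_{ji} \neq 0$. So the new
pair is of the same kind.

The closure of this class is therefore stable under all reproductions. It
contains the pairs in which the $y_i$ have no zeros, so it contains every
regular germ, restricted to a small disc. Thus a regular pair is fertile
locally, and hence globally. The other assertions follow.
\end{proof}

Fix a point $x$. Choose a weight $\la$ with $\lan \la,\chal_i \ran =
\on{ord}_x T_i$, and put $\ga = \sum_i (\on{ord}_x y_i) \al_i$. We call
$\la-\ga$ the {\em local weight} at $x$. By \eqref{wronskian}, the two
distinct orders of vanishing in the $i$th pencil are
$$
\on{ord}_x y_i \qquad \text{and} \qquad \on{ord}_x y_i + \lan
\la-\ga+\rho,\chal_i \ran.
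$$
Hence a reproduction either preserves the local weight or applies the dot
action of $s_i$ to it.

For a limit pair we may lower the orders until the local weight becomes
dominant. The pair is regular at $x$ if and only if this dominant weight is
$\la$. In that case $\la-\ga = \si \cdot \la$ for a unique $\si \in W$,
which we call the {\em type} at $x$.

\subsection{Populations}

Let $T$ be given by \eqref{T}. A {\em population} is an equivalence class
of regular tuples of monic polynomials under reproduction. The weight of a
tuple is $\nu = \sum_s \la_s - \sum_i (\deg y_i) \al_i$. The two degrees in
its $i$th pencil are $\deg y_i$ and $\deg y_i + \lan \nu+\rho,\chal_i
\ran$.

\begin{prop} \label{populations}
Every population contains solutions of \eqref{BAE}, and it contains exactly
one tuple of dominant weight.
\end{prop}

\begin{proof}
Make a generic reproduction in direction $i$. At each marked point and each
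old root, the type $\si$ is replaced by the shorter of $\si$ and $s_i\si$.
The new roots have type $s_i$. After cycling through $I$ sufficiently many
times, we obtain a tuple with distinct roots away from the $z_s$. This is a
solution of \eqref{BAE}.

Call a reproduction {\em descending} if it lowers the degree. A tuple has
at most one such reproduction in each direction, and it has none if and
only if its weight is dominant. Descending reproductions generate the
equivalence relation, and every chain of them terminates. By the diamond
lemma, it remains to show that two descents of a tuple, in directions $i
\neq j$, have a common descendant.

Continue to descend in the directions $i,j$ for as long as possible. The
weight $\nu+\rho$ is negative on $\chal_i$ and $\chal_j$, and is conjugate
under $\lan s_i,s_j \ran$ to a weight that is positive on both. So this
group is finite. Absorb the other $y_k$ into $T_i$ and $T_j$. The two final
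tuples then define Miura structures, with dominant weights at infinity, on
the same monodromy-free oper for a semisimple Lie algebra of rank two. By
\cite[Theorem 3.1]{F}, such an oper has only one Miura structure of
dominant weight: it is the one-point Schubert cell. So the two tuples
coincide.
\end{proof}

\subsection{Local deformations}

Fix a pair that is regular at $x$, with $\la$ and $\ga$ as above. We
consider nearby pairs on a small disc around $x$, with
$$
T_i = (t-z)^{\lan \la,\chal_i \ran} U_i,
$$
where $z$ is close to $x$ and the $U_i$ have no zeros. If $x$ is not a
marked point, then $\la=0$ and we omit $z$.

For invertible functions $u_i$, the substitution
\begin{equation} \label{units}
y_i \mapsto y_i/u_i, \qquad T_i \mapsto T_i \prod_{j \in I} u_j^{-a_{ij}}
\end{equation}
commutes with reproduction. So we may normalize the $y_i$ to be monic
polynomials with all their roots in the disc. Given a large integer $K$,
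let $\mc J_x$ be the finite-dimensional manifold of the data
$$
z, \qquad (y_i), \qquad U_i'/U_i \ \ \text{modulo} \ \ \Bigl( (t-z)\prod_j
y_j \Bigr)^K.
$$

\begin{prop} \label{smooth}
Near the given pair, regularity depends only on the image in $\mc J_x$, and
the regular pairs form a submanifold $\mc R_x \subset \mc J_x$ of
codimension $|\ga|$. In $\mc R_x$, the pairs of type $\si$ at $z$ have
codimension $l(\si)$. The pairs having type $\si \neq 1$ at some other
point have codimension at least $l(\si)-1$.
\end{prop}

\begin{proof}
To test regularity at a point one performs at most $|\ga|$ reproductions
that lower the orders. Each requires the vanishing of one residue, and each
loses a bounded number of terms of the Taylor expansions. This proves the
first assertion, for $K$ large.

Choose the closed disc so small that a fixed chain of reproductions
removing the zeros at $x$ is defined on it and creates no other zeros. Let
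$\mc H$ be the Banach algebra of power series that converge absolutely on
the disc. Let $\mc P$ be the Banach manifold of all $(z,U,y)$, where $U_i
\in \mc H^\times$, and $y_i \in \mc H$ has no zeros on the boundary. Let
$\mc Z \subset \mc P$ be the set of regular pairs.

Apply formula \eqref{integral} to Laurent series on the boundary circle,
discarding the residue of the integrand and the negative powers in the
result. This extends a reproduction $\mathbf r$ to a holomorphic map
between open subsets of $\mc P$. The same is true of $\mathbf r^{-1}$.
Hence, if $\mc Z$ is a submanifold near $\mathbf r(p)$, then it is a
submanifold near $p$, being the image of a submanifold under a map with a
holomorphic left inverse. Near a pair without zeros we have $\mc Z = \mc
P$. So $\mc Z$ is a submanifold near the given pair, and near all pairs
obtained from its neighbors by reproductions.

Let $\Sigma_\si$ be the set of $(p,t)$ such that $t \neq z$ and $p \in \mc
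Z$ has type $\si$ at $t$. We show by induction that it is a submanifold of
codimension $l(\si)$ in the product of $\mc Z$ with the open disc. The set
$\Sigma_1$ is open. Let $(p,t) \in \Sigma_\si$ and $l(s_i\si) < l(\si)$.
Choose a reproduction $\mathbf r$ that lowers the order of $y_i$ at $t$,
say to $d$. Orders of vanishing are semicontinuous, so locally $\Sigma_\si
\subset \mathbf r^{-1}(\Sigma_{s_i\si})$. It is cut out there by the
equation $y_i^{(d)}(t) = 0$. This equation has non-zero derivative along
the curve $y_i + c\,\wt y_i$, which completes the induction. The same
argument applies to the type at $z$.

By Weierstrass preparation and division, $\mc P \to \mc J_x$ is a
holomorphic submersion. All the sets above are unions of its fibers, so our
statements descend to $\mc J_x$. In particular, pairs whose roots are
distinct and different from $z$ are dense in $\mc R_x$. Near such a pair
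$\mc R_x$ is defined by $|\ga|$ Bethe Ansatz equations. Their differentials
are independent, as one sees by varying $U$.
\end{proof}

\subsection{Auxiliary points} \label{auxiliary}

Let $y$ be a tuple of monic polynomials that is regular at each of its
roots. In this subsection and in Section \ref{vectors} we allow arbitrary
complex weights, and arbitrary highest weight modules, at those marked
points that are not roots of $y$.

Put $\mc R = \prod_x \mc R_x$, where $x$ runs over the roots of $y$. Choose
{\em auxiliary points} $p_1,\ldots,p_r$, distinct from the roots and from
the $z_s$. Give them the small complex weights $\sum_i \ep_{k,i} \omega_i$,
where the $\omega_i$ are fundamental weights. This adds $\sum_k
\ep_{k,i}/(t-p_k)$ to $T_i'/T_i$.

For large $r$ these functions realize all jets of a given order at the
points $x$. So the map from the space of $(y,z,\ep)$ to $\prod_x \mc J_x$
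is a submersion. Let $\mc X_y$ be the germ at $(y,z,0)$ of the preimage of
$\mc R$. It is a manifold of the same dimension as the space of parameters
$(z,\ep)$.

Call a point of $\mc R$ or of $\mc X_y$ {\em generic} if its roots are
distinct and differ from the marked points. Generic points of $\mc X_y$ are
solutions of \eqref{BAE} with the auxiliary points included. Call a point
{\em simple} if its types have length at most $1$ at the marked points and
at most $2$ elsewhere. By Proposition \ref{smooth}, the generic points are
dense, and the points that are not simple lie in an analytic subset of
codimension at least two.

At a simple point, every collision is a {\em cluster} of $k+1$ roots of one
color $i$ at a center $u$. Either $u=z_s$ and $k = \lan \la_s,\chal_i
\ran$, or $u$ is a root of color $j \neq i$ and $k = -a_{ij}$.

\section{Bethe vectors} \label{vectors}

\subsection{The weight function}

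An {\em arrangement} is a distribution of the letters $1,\ldots,m$ into $N$
words, possibly empty. Put
$$
\psi(w) = \sum \ \bigotimes_{s=1}^N \frac{f_{i_{a_1}} \cdots f_{i_{a_k}}
v_{\la_s}}{(w_{a_1}-w_{a_2}) \cdots (w_{a_{k-1}}-w_{a_k})(w_{a_k}-z_s)},
$$
where the sum is over all arrangements and $a_1 \ldots a_k$ is the $s$th
word. The formula makes sense with arbitrary elements $x_a \in \n_-$ in
place of the $f_{i_a}$, and arbitrary vectors in place of the $v_{\la_s}$.

All poles of $\psi$ are simple. The residue at $w_a=w_b$ is obtained by
deleting $a$ and replacing $x_b$ by $[x_a,x_b]$. The residue at $w_a=z_s$
is obtained by deleting $a$ and applying $x_a$ to the $s$th vector. In
particular, there are no poles between points of equal color. Iterated
residues produce all monomials, so the values of $\psi$ span the weight
space of weight $\nu$.

\begin{lem} \label{identities}
For any Cartan matrix and any highest weights the following hold.
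\begin{enumerate}
\item $e_i \psi(w) = \sum_{i_a=i} B_a(w)\, \psi(w \setminus w_a)$.

\item If $N=1$ and $V$ is a Verma module, then the character $f_i \mapsto
1$ of $U(\n_-)$ sends $\psi(w)$ to $\prod_a (w_a-z_1)^{-1}$.

\item $\bigl( \sum_{i_a=i} w_a - \sum_s z_s N_{s,i} \bigr) \psi(w) \in \n_-
V$.

\item Let $w$ and $w'$ be solutions of \eqref{BAE} with the same colors. If
they define different tuples of polynomials, then $S(\psi(w),\psi(w'))=0$.
Moreover,
$$
S(\psi(w),\psi(w)) = D(w) := \det\left(-\pa B_a/\pa w_b\right).
$$
\end{enumerate}
\end{lem}

\begin{proof}
Regard $z_s$ as a final letter of the $s$th word. Inserting $a$ between two
neighboring letters $c,d$ multiplies the coefficient of an arrangement by
$(w_a-w_d)^{-1} - (w_a-w_c)^{-1}$. At the beginning of a word the second
term is absent. So the sum over all insertions to the left of a fixed
letter $b$ telescopes to $(w_a-w_b)^{-1}$. The operator $e_i$ deletes a
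letter $a$ of color $i$ from the $s$th word with the factor $\lan
\la_s,\chal_i \ran - \sum_b a_{i i_b}$, where $b$ runs over the letters to
the right of $a$. This proves (1).

Consider a forest on the letters, rooted at the points $z_s$, and let
$p(a)$ be the parent of $a$. Call an arrangement compatible with the forest
if each $p(a)$ lies to the right of $a$ in the same word. Removing the
leaves one at a time, we obtain from the telescoping that
\begin{equation} \label{forest}
\sum_{\text{compatible}} (\text{coefficient of the arrangement}) = \prod_a
\frac{1}{w_a-w_{p(a)}}.
\end{equation}
Statement (2) is the case in which every parent is $z_1$.

For a non-empty set $J$ of letters put
$$
X_J = \sum \frac{f_{i_{a_1}} \cdots f_{i_{a_k}}}{(w_{a_1}-w_{a_2}) \cdots
(w_{a_{k-1}}-w_{a_k})},
$$
summed over the orderings of $J$. Let $\psi_J(z) \in U(\n_-)$ be the weight
function of $J$ with one marked point $z$. Formula \eqref{forest} for two
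paths shows that the coproduct of $\psi_J$ is $\sum \psi_{J'} \otimes
\psi_{J \setminus J'}$, summed over $J' \subset J$. Since $\psi_J = -X_J/z
+ O(z^{-2})$, the element $X_J$ is primitive, so $X_J \in \n_-$. Now, in
each arrangement, write $w_a-z_s$ as the sum of the consecutive differences
to the right of $a$. The vector in (3) becomes $\sum_J n_i(J) X_J \psi(w
\setminus J)$, where $n_i(J)$ is the number of letters of color $i$ in $J$.
This proves (3).

The value of $S$ on two monomials is a sum over the color-preserving
matchings of their letters. A matching contributes $\prod_a (\lan
\la_s,\chal_{i_a} \ran - \sum_b a_{i_a i_b})$, where $b$ runs over the
letters lying to the right of $a$ in both words. To expand this product is
to choose a forest compatible with both arrangements. Put
$$
c_{ab} = \frac{-a_{i_a i_b}}{(w_a-w_b)(w'_a-w'_b)}, \qquad c_{as} =
\frac{\lan \la_s,\chal_{i_a} \ran}{(w_a-z_s)(w'_a-z_s)}.
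$$
By \eqref{forest}, the identity matching contributes the sum of $\prod_a
c_{a,p(a)}$ over all forests. By the matrix-tree theorem for directed
graphs, this sum is $\det C(w,w')$, where $C_{ab} = -c_{ab}$ for $a \neq b$
and $C_{aa} = \sum_{b \neq a} c_{ab} + \sum_s c_{as}$. Thus
\begin{equation} \label{scalar}
S(\psi(w),\psi(w')) = \sum_\pi \det C(w,\pi w'),
\end{equation}
where $\pi$ runs over the color-preserving permutations. Direct computation
gives
$$
C(w,w')\,(w-w') = B(w')-B(w), \qquad C(w,w) = -\pa B/\pa w.
$$
So for two solutions every term of \eqref{scalar} with $\pi w' \neq w$
vanishes. This proves (4).
\end{proof}

\subsection{Colliding roots}

Return to the setting of Section \ref{auxiliary}. Let $\wh V$ be the tensor
product of $V$ with the Verma modules at the auxiliary points. As a vector
space it does not depend on $\ep$, and its form $S_\ep$ is polynomial in
$\ep$. Let $\wh\psi$ be its weight function. The component of $\wh\psi$
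along the auxiliary highest weight vectors is $\psi$.

\begin{prop} \label{extension}
The functions $\psi$ and $\wh\psi$ extend holomorphically from the generic
points to $\mc R$, and hence to $\mc X_y$. The form
$$
\Omega = D^{-1}\, dz \wedge d\ep
$$
extends to a holomorphic form of top degree on $\mc X_y$. Here $D$ is the
determinant of Lemma \ref{identities}(4), with the auxiliary points
included.
\end{prop}

\begin{proof}
By Hartogs' theorem, it suffices to work near a simple point. Consider a
cluster with center $u$, and put $\tau = t-u$. Let $\tau_a = w_a-u$ be its
roots, and put
$$
P(\tau) = \prod_a (\tau-\tau_a) = \tau^{k+1} + b_k \tau^k + \ldots + b_0.
$$
The equations for these roots have the form
$$
B_a = \frac{k}{\tau_a} + E(\tau_a) - \frac{P''(\tau_a)}{P'(\tau_a)},
$$
where $E = \sum E_n \tau^n$ is holomorphic and independent of $b$.
Therefore
\begin{equation} \label{remainder}
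B_a = \frac{c(\tau_a)}{\tau_a P'(\tau_a)},
\end{equation}
where $c = \sum_{n=0}^k c_n \tau^n$ is the remainder of $kP' + \tau E P' -
\tau P''$ modulo $P$. For $1 \leq n \leq k+1$ we find
$$
c_{n-1} = n(k+1-n)\, b_n - \sum_{q<n} (k+1-q) E_{n-1-q}\, b_q + O(b^2),
$$
the first term being absent for $n=k+1$.

By the implicit function theorem, the equations $c_0=\ldots=c_{k-1}=0$
express $b_1,\ldots,b_k$ as holomorphic multiples of $b_0$. After this
substitution $c_k = b_0 g$, with $g$ holomorphic. At $b_0=0$ the function
$g$ equals $-(k+1)E_k$ plus a polynomial in $E_0,\ldots,E_{k-1}$.

The function $b_0 \wh\psi$ is holomorphic and symmetric in the $\tau_a$, so
it is holomorphic in $b$. Its value at $b=0$ is an iterated residue, which
involves $f_i^{k+1} v_{\la_s}$ or $(\ad f_i)^{k+1} f_j$. Both vanish. Hence
$b_0\wh\psi$ lies in the ideal $(b_0,\ldots,b_k)$, which on $\mc R$ is
generated by $b_0$. If there are several clusters, their variables are
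independent, and the corresponding function lies in the product of their
ideals. This proves the first assertion.

Up to sign, $\Omega$ is the Gelfand--Leray form $dw \wedge dz \wedge
d\ep/dB$. Let $\Delta$ be the Vandermonde determinant of the $\tau_a$. For
the variables of the cluster we have $db = \pm\Delta\, dw$. On the set of
solutions, \eqref{remainder} gives $dB = \pm dc/(b_0\Delta)$. So the
cluster contributes the factor $\pm b_0\, db/dc$. When $b_1,\ldots,b_k$ are
eliminated, this becomes $db_0/dg$ times an invertible function.

If $u$ is a root of color $j$, its own equation contains the term $-a_{ji}
P'(0)/P(0)$. This term has now become holomorphic; for $k=0$ it is zero.

Thus $\Omega$ is, up to an invertible factor, the Gelfand--Leray form of a
holomorphic system of equations. It consists of one equation $g=0$ for each
cluster and the equations $B_a=0$ for the remaining roots. Their
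differentials with respect to $\ep$ are independent, by the formula for $g$
and the choice of the auxiliary points. So they define a manifold, which
contains $\mc X_y$ and has the same dimension. Hence $\Omega$ is
holomorphic.
\end{proof}

The {\em Bethe vector} $\psi(y) \in V$ is the value of this extension at
$y$. By continuity it is singular, and it satisfies statements (2) and (3)
of Lemma \ref{identities}.

\section{Limits of Miura opers} \label{limits}

\begin{lem} \label{one point}
Let $(T,y)$ be a limit pair on $\C$ with $T_i = t^{\lan \la,\chal_i \ran}$
and with polynomial $y_i$. Suppose that it is regular outside $0$, and that
$\nu = \la - \sum_i (\deg y_i)\al_i$ is dominant. Then $y$ has no roots
outside $0$.
\end{lem}

\begin{proof}
The local weight at $0$ has the form $\si \cdot \la'$, with $\la'$ dominant
integral. Suppose that there are non-zero roots $w_a$. They form a tuple
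that is regular at its roots, for a single marked point $0$ of weight $\si
\cdot \la'$. Its Bethe vector in $M_{\si \cdot \la'}$ is singular of weight
$\nu$. It is non-zero, because by Lemma \ref{identities}(2) it maps to
$\prod_a w_a^{-1}$. But $M_{\si \cdot \la'} \subset M_{\la'}$ and $\nu <
\si \cdot \la' \leq \la'$. This contradicts Theorem 3.
\end{proof}

\begin{lem} \label{closed}
Let regular pairs $(T^{(n)},y^{(n)})$ converge to a pair $(T,y)$ near $x$.
Suppose that, near $x$, the functions $T_i^{(n)}$ have no zeros other than
a single point $z^{(n)}$, which tends to $x$. Then $(T,y)$ is regular at
$x$.
\end{lem}

\begin{proof}
By Lemma \ref{fertile} we may assume that the local weight $\la-\ga$ of the
limit is dominant. Suppose that $\ga \neq 0$. Then $|\ga|$ roots of
$y^{(n)}$ tend to $x$.

First let $\la=0$. We argue by induction on $|\ga|$. The roots in question
do not all coincide, because $-\ga \notin W \cdot 0$. Put the origin at one
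of them, and rescale $t$ so that the farthest one has modulus $1$. After we
normalize constants, a subsequence converges on $\C$ to a polynomial pair
$(1,Y)$ of weight $-\ga$. It has a root at $0$ and a root of modulus $1$.
At each non-zero point its total order of vanishing is less than $|\ga|$,
so it is regular there by induction. This contradicts Lemma \ref{one
point}.

In general, the roots are not all equal to $z^{(n)}$, because $\la-\ga
\notin W \cdot \la$. Put the origin at $z^{(n)}$ and rescale as before. By
the first case, the limit is regular outside $0$. It has a root of modulus
$1$, which again contradicts Lemma \ref{one point}.
\end{proof}

\begin{prop} \label{compact}
There is a constant $C$, independent of $z$, such that the roots of every
$y \in \Op_\nu(z)$ have modulus at most $C \max_s |z_s|$. If $z^{(n)}$
tends to a configuration $z$ of distinct points, then any sequence $y^{(n)}
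\in \Op_\nu(z^{(n)})$ has a subsequence converging to an element of
$\Op_\nu(z)$. The set $\Op_\nu(z)$ is finite.
\end{prop}

\begin{proof}
If there were no such $C$, we could rescale a sequence of tuples so that
the largest root has modulus $1$ and all marked points tend to $0$. The
limit of a subsequence would be regular outside $0$ by Lemma \ref{closed},
contrary to Lemma \ref{one point}. The second assertion now follows from
Lemma \ref{closed}. So $\Op_\nu(z)$ is compact. By Proposition \ref{smooth}
it is an analytic subset of an affine space, and therefore it is finite.
\end{proof}

\section{The Gaudin model and the Bethe Ansatz} \label{model}

\subsection{Construction of the hamiltonians} \label{construction}

Let $y \in \Op_\nu(z)$. We use the same auxiliary points for all such $y$.
By Proposition \ref{compact}, the projection of $\mc X_y$ to the space of
$(z,\ep)$ is a finite map of germs of manifolds of equal dimension. Let
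$\mu_y$ be its degree, and let $\mc O_y$ be the local algebra of its
central fiber. This algebra is a complete intersection of dimension
$\mu_y$. It is generated by the coefficients of the polynomials $y_i$.

A general fiber consists of $\mu_y$ generic points, at which $D \neq 0$.
For a function $F$ on $\mc X_y$, define an operator on the weight space of
depth $\beta$ in $\wh V$ by
$$
\Pi_y(F) = \sum_{\text{fiber}} \frac{F}{D}\; \wh\psi \;
S_\ep(\wh\psi,\,\cdot\,).
$$
The trace of a holomorphic form of top degree under a finite map is
holomorphic. Its value at the central point is given by the Grothendieck
residue, which is a non-degenerate functional on $\mc O_y$ \cite[Ch.
5]{GH}. So by Proposition \ref{extension}, $\Pi_y(F)$ is holomorphic in
$(z,\ep)$. Lemma \ref{identities}(4) gives
$$
\Pi_y(F)\Pi_y(G) = \Pi_y(FG), \qquad \Pi_y(F)\Pi_{y'}(G) = 0 \quad (y \neq
y'),
$$
and shows that $\Pi_y(1)$ is an idempotent of rank $\mu_y$.

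At $\ep=0$ these operators kill the radical of $S_0$, and the quotient of
$\wh V$ by this radical is $V$. They therefore induce operators $Q_y(F)$ on
the weight space $V[\nu]$. These are symmetric for $S$, satisfy the same
relations and have the same traces. If $\Omega = u\, dx$ in local
coordinates on $\mc X_y$, then
\begin{equation} \label{residue}
Q_y(F)\, v = \on{Res}_y \bigl( F u \, S(\psi,v)\, \psi \bigr).
\end{equation}

\begin{prop} \label{local}
The image of $Q_y(1)$ lies in $\Sing_\nu V$, and it is a free $\mc
O_y$--module of rank one. The vector $\psi(y)$ is non-zero and spans the
only eigenline in this image.
\end{prop}

\begin{proof}
The function $\wh\psi$ takes singular values on $\mc X_y$, which gives the
inclusion. By \eqref{residue}, $Q_y(1)$ is the composition
$$
V[\nu] \to \mc O_y \to \mc O_y^* \to V[\nu]
$$
of the maps $v \mapsto S(\psi,v)$, $G \mapsto \on{Res}_y(uG\,\cdot\,)$ and
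$\theta \mapsto \theta(\psi)$. Its rank is $\mu_y = \dim \mc O_y$. Hence
the first map is onto, the second is bijective and the third is injective.
So the third map identifies the image with the module $\mc O_y^* \simeq \mc
O_y$. The only eigenline in $\mc O_y^*$ is spanned by evaluation at $y$,
and evaluation at $y$ is sent to $\psi(y)$.
\end{proof}

For a polynomial $F$ in the coefficients of a tuple, put
$$
Q(F) = \sum_{y \in \Op_\nu(z)} Q_y(F), \qquad Q_i(t) = Q(y_i(t)).
$$
These operators do not depend on the auxiliary points. Indeed, we may add
more points and then set their weights to zero. By Proposition
\ref{compact}, for $z'$ close to $z$ the set $\Op_\nu(z')$ is the union of
the fibers of the $\mc X_y$ over $(z',0)$. So $Q(F)$ is a holomorphic
function on the space of configurations of $N$ distinct points.

\subsection{Real marked points}

\begin{prop} \label{real}
Let $z$ be real. Then every $y \in \Op_\nu(z)$ is real and has $\mu_y=1$.
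The vectors $\psi(y)$ are real and pairwise orthogonal.
\end{prop}

\begin{proof}
Orthogonality follows from Lemma \ref{identities}(4) by continuity. Complex
conjugation preserves $\Op_\nu(z)$, and $\psi(\overline y) =
\overline{\psi(y)}$. Since $\psi(y) \neq 0$, Proposition \ref{positive}
gives $S(\psi(y),\psi(\overline y))>0$. Hence $y=\overline y$. If
$\mu_y>1$, we could let two different points of a general fiber tend to
$y$. This would give $S(\psi(y),\psi(y))=0$.
\end{proof}

\begin{prop} \label{polynomial}
The operators $Q(F)$ are polynomial in $z$, and $Q(1)$ does not depend on
$z$.
\end{prop}

\begin{proof}
The matrix entries of $\Pi_y(F)$ are algebraic functions of $(z,\ep)$,
because the points of a general fiber are isolated solutions of
\eqref{BAE}. They are holomorphic, so their restrictions to $\ep=0$ are
algebraic as well. Thus the entries of $Q(F)$ are single-valued holomorphic
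algebraic functions on the configuration space. Hence they are rational,
with poles only on the hyperplanes $z_s=z_{s'}$.

For real $z$, Proposition \ref{real} shows that the norm of $Q(F)$ is the
largest of the numbers $|F(y)|$. By Proposition \ref{compact}, this norm is
bounded on bounded sets. Since the hyperplanes are real, there are no
poles. Finally, $Q(1)$ is a polynomial of norm at most $1$ on $\R^N$, so it
is constant.
\end{proof}

\subsection{Completeness of the Bethe Ansatz}

\begin{thm} \label{complete}
The image of $Q(1)$ is all of $\Sing_\nu V$.
\end{thm}

\begin{proof}
We may assume that $\beta \neq 0$. Fix a real $z$, and let $\xi \in
\Sing_\nu V$ be a real vector orthogonal to all $\psi(y)$, $y \in
\Op_\nu(z)$. We have to show that $\xi=0$.

For each $i$, add $2\beta_i$ new marked points of weight $\omega_i$. Let
$V'$ be the enlarged tensor product, and put $\nu' = \nu + \sum_i 2\beta_i
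\omega_i$. Let $\psi'$ and $Q'(1)$ be the weight function and the projector
for $V'$ and $\nu'$. Let $\xi' \in \Sing_{\nu'} V'$ be the tensor product
of $\xi$ with the new highest weight vectors. We claim that
\begin{equation} \label{claim}
Q'(1)\, \xi' = 0.
\end{equation}

Place the new points at $n u_k$, where the $u_k$ are distinct positive
numbers and $n \to \infty$. The projector $Q'(1)$ does not depend on $n$,
and the Bethe vectors form an orthogonal basis of its image. So it suffices
to show that every sequence $y^{(n)}$ of regular tuples of weight $\nu'$
has a subsequence along which
\begin{equation} \label{angle}
S(\xi',\psi'(y^{(n)})) \big/ \| \psi'(y^{(n)}) \| \to 0.
\end{equation}
Let $r_n$ be the largest modulus of a root of $y^{(n)}$. We pass to
subsequences freely.

Suppose first that $r_n$ is bounded. The new factors of the $T_i$, suitably
normalized, tend to $1$. By Lemma \ref{closed}, $y^{(n)}$ tends to some $y
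\in \Op_\nu(z)$. By Proposition \ref{extension}, the component of
$\psi'(y^{(n)})$ along the new highest weight vectors tends to $\psi(y)$.
This vector is non-zero and orthogonal to $\xi$, so \eqref{angle} holds.

Now suppose that $r_n \to \infty$. The ratio $r_n/n$ is bounded, by
Proposition \ref{compact}. It does not tend to zero. Otherwise, rescaling
by $r_n$ would send the old marked points to $0$ and the new ones to
infinity, and the limit would contradict Lemma \ref{one point}.

Rescale by $n$. The limit $Y$ has a non-zero root, and it is regular
outside $0$ by Lemma \ref{closed}. Lowering its orders at $0$ leads to a
dominant local weight $\la' = \sum_s \la_s - \sum_i \delta_i \al_i$. By
\eqref{units}, the polynomials $\wt Y_i = Y_i/t^{\delta_i}$ form a regular
tuple of weight $\nu'$ for the marked points $0$ and $u_k$, where $0$
carries the weight $\la'$. Its Bethe vector $v$ is real, non-zero and
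singular. Let $N_k$ count the generators $f_i$ in the tensor factor at
$u_k$. Lemma \ref{identities}(3), summed over $i$, gives
$$
(\text{sum of the roots of } Y)\; S(v,v) = \sum_k u_k\, S(v,N_k v).
$$
The right hand side is positive. Otherwise $v$ would be the tensor product
of a singular vector of $V_{\la'}$ with highest weight vectors. This is
impossible, since $V_{\la'}$ is irreducible and $\wt Y$ has a root.

So the sum $\Sigma_n$ of the roots of $y^{(n)}$ tends to infinity. Apply
Lemma \ref{identities}(3) once more, now pairing with $\xi'$. The new
marked points do not contribute, and we obtain
$$
\Sigma_n \, S(\xi',\psi'(y^{(n)})) = \sum_{s=1}^N \sum_i z_s\,
S(N_{s,i}\,\xi',\psi'(y^{(n)})).
$$
The right hand side is $O(\|\psi'(y^{(n)})\|)$. This gives \eqref{angle},
and \eqref{claim} is proved.

Now let $w_1,\ldots,w_m$ be {\em any} distinct points, different from the
$z_s$, and let $y$ be the corresponding tuple. We can position the new
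marked points so that $w$ solves the enlarged Bethe Ansatz equations.
Indeed, for each $i$ with $\beta_i>0$ choose a polynomial $G_i$ of degree
less than $2\beta_i$ such that
$$
G_i(w_a) = 1, \qquad G_i'(w_a) = -B_a(w) \qquad (i_a=i).
$$
Put the new points of weight $\omega_i$ at the zeros of $G_i + c_i y_i^2$.
For generic constants $c_i$, all marked points are distinct and differ from
the $w_a$.

By Proposition \ref{local}, $\psi'(w)$ lies in the image of $Q'(1)$. This
projector is constant on the complex configuration space, so \eqref{claim}
gives
$$
S(\xi,\psi(w)) = S(\xi',\psi'(w)) = 0.
$$
The vectors $\psi(w)$ span $V[\nu]$, and therefore $\xi=0$.
\end{proof}

\subsection{Proof of Theorems 1 and 2}

By Theorem \ref{complete} and Proposition \ref{local}, for every
configuration $z$ we have
$$
\Sing_\nu V \simeq \bigoplus_{y \in \Op_\nu(z)} \mc O_y,
$$
and $Q(F)$ acts as multiplication by $F$. The coefficients of a tuple
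separate the points of $\Op_\nu(z)$ and generate each $\mc O_y$. Together
with Propositions \ref{local} and \ref{polynomial}, this proves Theorem 1.

Proposition \ref{real} now gives the first assertion of Theorem 2. In
particular, the joint spectrum of the $Q_i(t)$ is simple for real $z$.
These operators are polynomial in $z$, so their joint spectrum is simple on
a non-empty Zariski open set. Wherever it is simple, $\Op_\nu(z)$ has $\dim
\Sing_\nu V$ elements. By Proposition \ref{populations}, this is the number
of populations containing a tuple of weight $\nu$. Theorem 2 follows.

Finally, by Lemma \ref{identities}(3), the operator $H_i$ multiplies
$\psi(y)$ by the sum of the roots of $y_i$. This proves \eqref{first} for
real $z$, and hence for all $z$. \qed

\begin{remark} \label{gaudin}
Let $\g$ be symmetrizable. At generic points of $\mc X_y$, the vectors
$\wh\psi$ are eigenvectors of the quadratic Gaudin hamiltonians of $\wh V$
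\cite{RV}, which are symmetric for $S_\ep$. So these hamiltonians commute
with the $\Pi_y(F)$. Setting $\ep=0$, we see that the Gaudin hamiltonians
of $V$ commute with the $Q(F)$. A commutative algebra is its own commutant
in its regular representation. Hence the Gaudin hamiltonians belong to the
algebra of Theorem 1.
\end{remark}

\end{document}
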